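\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\del}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}

\title{Global regularity of large vortex solutions for an energy-critical quasilinear Schr\"odinger equation in $\BR^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global existence of smooth vortex solutions of any size and any nonzero degree for quasilinear Schr\"odinger equations in $\BR^2$. The result covers the superfluid film equation and the equation for self-channeling of laser beams in their physical dimension, where the energy is critical. The main step shows that no energy flows into the parabolic region ending at a hypothetical singularity. As a consequence, vortex solitons of least energy are orbitally stable for all time within their symmetry class.
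\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for
\begin{equation}\label{eq}
i\pa_t z=-\Delta z+W(x)z-l(|z|^2)z-k\,\Delta h(|z|^2)\,h'(|z|^2)z,\qquad x\in\BR^N,
\end{equation}
with real $W,l,h$ and $k$. The choice $h(s)=s$, $k>0$ is Kurihara's model of a superfluid film \cite{Ku}. The choice $h(s)=(1+s)^{1/2}$, $k=-2$ describes the cross-section of an intense laser beam in a plasma \cite{BHS}. In both models the physical dimension is $N=2$.

Standing waves of \eqref{eq} were constructed by Poppenberg, Schmitt and Wang \cite{PSW}, by Liu, Wang and Wang \cite{LWW} and, for the critical power and radial potentials, by Moameni \cite{Mo}. Much less is known about the evolution itself. Smooth solutions exist for a short time \cite{Po,Co,CJS}; see \cite{KPV,MMT} for general quasilinear equations. In dimension $N\geq2$, global existence theorems are available for small data \cite{BHS,IT2}, and also for small perturbations of a constant state in the related Euler--Korteweg system \cite{AH}. For large data the conservation laws often bound the energy norm, but the local theory needs more derivatives than the energy controls. For this reason the orbital stability theorem of Colin, Jeanjean and Squassina \cite{CJS} holds only up to the time of existence of the solution.

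The conserved quantities are the mass $\int\rho\,dx$, where $\rho=|z|^2$, and the energy
$$\mathcal E(z)=\int\Big(|\nabla z|^2+\frac k2|\nabla h(\rho)|^2+W\rho-L(\rho)\Big)dx,\qquad L(\rho)=\int_0^\rho l .$$
The scaling $z(\la^2t,\la x)$ preserves the principal part of \eqref{eq} and the amplitude of $z$. When $N=2$ it also preserves the first two terms of $\mathcal E$. Thus the problem is energy-critical, and the conservation laws allow the gradient of a bounded solution to blow up. We show that this does not happen for vortices.

From now on $N=2$, $h,l\in C^\infty([0,\infty))$, and $W$ is smooth, radial and bounded with all its derivatives. We assume that, for all $\rho\geq0$,
\begin{align*}
a(\rho)^2:=1+2k\rho h'(\rho)^2&>0, \tag{$A_1$}\\
\big(\rho\,a(\rho)^2\big)'&>0, \tag{$A_2$}
\end{align*}
and we take $a>0$. Both conditions hold for $h(s)=s$, $k\geq0$, and for $h(s)=(1+s)^{1/2}$, $k\geq-2$. A \emph{vortex of degree} $m\in\mathbb Z\setminus\{0\}$ is a function of the form $e^{im\vartheta}z(r)$ in polar coordinates, with $z(r)$ complex. We denote by $H^s_m$ the space of vortices of degree $m$ in $H^s(\BR^2)$, and set $H_m^\infty=\bigcap_sH^s_m$.

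\begin{Th}\label{main}
Assume $(A_1)$ and $(A_2)$, and let $m\neq0$, $z_0\in H^\infty_m$. Let $z\in C^\infty([0,T);H^\infty_m)$ be the maximal solution of \eqref{eq} with $z(0)=z_0$.
\begin{enumerate}
\item[(i)] If $T<\infty$, then $\sup_{t<T}\|z(t)\|_{L^\infty}=\infty$.
\item[(ii)] Suppose that $l$ is bounded above, or that $h(s)=s$, $k>0$ and $\max(l(s),0)=o(s^2)$ as $s\to\infty$. Then the solution exists and is smooth for all $t\in\BR$.
\end{enumerate}
\end{Th}

Part (ii) includes the laser equation, for which $l(s)=1-(1+s)^{-1/2}$. It includes the film equation with the focusing cubic term, or with any smooth defocusing term. The growth condition is sharp. Indeed, for $h(s)=s$, $l(s)=s^2$ and $W=0$, the virial identity gives $\frac{d^2}{dt^2}\int|x|^2\rho\,dx\leq16\mathcal E$, so solutions of negative energy and finite variance blow up (compare \cite{CJS}).

\begin{Cor}\label{stab}
Let $h(s)=l(s)=s$, $k>0$, $W=0$ and $m\neq0$. Suppose that
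$$I_M=\inf\{\mathcal E(z):z\in H^1_m,\ \|z\|_{L^2}^2=M\}<0,$$
which is the case for large $M$. Then the set $\mathcal G$ of minimizers is nonempty. For each $\varepsilon>0$ there is $\del>0$ such that every $z_0\in H^\infty_m$ with $\operatorname{dist}_{H^1}(z_0,\mathcal G)<\del$ gives a global solution with $\operatorname{dist}_{H^1}(z(t),\mathcal G)<\varepsilon$ for all $t\in\BR$.
\end{Cor}

To our knowledge, Theorem \ref{main} is the first global regularity theorem for arbitrarily large data for an energy-critical Schr\"odinger equation whose dispersion depends on the solution. The closest earlier results concern equivariant and radial Schr\"odinger maps, and are due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} and to Gustafson and Koo \cite{GK}. Those flows become semilinear in a suitable gauge, and the proofs use Strichartz estimates and concentration-compactness. In \eqref{eq} the dispersion coefficient is $a(|z|^2)$, and no gauge removes it.

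We argue instead by non-concentration of energy, as Shatah and Tahvildar-Zadeh \cite{ST} did for wave maps. Finite speed of propagation is replaced by Lemma \ref{inflow}, which says that the energy entering the region $|x|\ls\sqrt{T-t}$ at high frequency tends to zero. Several tools are borrowed.
\begin{itemize}
\item The complex variable and the weighted energies of Section 2 are adapted from \cite{BDD}. The reduced field comes from \cite{CSU,GKT}, and the flattening of the metric from \cite{BP,IT1}.
\item Local mass conservation is combined with a localized virial identity as in \cite{Bo,Gr}. Incoming and outgoing waves are separated in the spirit of \cite{KTV}.
\item The interaction Morawetz identity is that of \cite{CGT,PV}. Its use in place of Strichartz estimates is inspired by \cite{IT1,WZ}.
\end{itemize}

Section 2 reduces \eqref{eq} to an equation on the half-line with constant dispersion. Section 3 studies that equation outside a parabola and rules out concentration of energy. Section 4 deduces Theorem \ref{main} and Corollary \ref{stab}.

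\section{Reformulation of the problem and preliminaries}

After a reflection of the plane we may take $m\geq1$. Put $\ell=l(\rho)-W$ and
$$u=z\exp\int_0^\rho\frac{a(s)-1}{2s}\,ds,\qquad f=\log\frac{|z|}{|u|},\qquad \sigma=\log a,\qquad b=\sqrt a .$$
Since $d\log|u|=a\,d\log|z|$, the map $z\mapsto u$ is a diffeomorphism of $\mathbb C$ onto a disc or onto $\mathbb C$. We regard $a,b,f,\sigma$ as functions of $u$. They are smooth real functions of $|u|^2$, and $a=1$ at $u=0$. Let $\pa,\bar\pa$ be the complex derivatives with respect to $u$, and set $\beta=2\pa f$. Then $1+\beta u=1/a$.

Where $z=\sqrt\rho\,e^{i\theta}\neq0$, equation \eqref{eq} reads
$$\rho_t=-2\dv(\rho\nabla\theta),\qquad \theta_t=-|\nabla\theta|^2+\frac{a^2}{2\rho}\Delta\rho+\Big(\frac{a^2}{4\rho}\Big)'|\nabla\rho|^2+\ell .$$
For $\Psi=\log u$ this says $\Psi_t=ia\Delta\Psi+i\nabla\Psi\cdot\nabla\Psi+i\ell$, with the complex bilinear dot product. By continuity, for smooth functions \eqref{eq} is equivalent to
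\begin{equation}\label{ueq}
u_t=ia(\Delta u+\beta\,\nabla u\cdot\nabla u)+i\ell u .
\end{equation}
The next statement is a variant of the local theory in \cite{Po,Co,CJS,BDD}. We include the argument because we need the continuation criterion.

\begin{Prop}\label{local}
For $z_0\in H^\infty_m$, equation \eqref{eq} has a unique maximal solution $z\in C^\infty([0,T);H_m^\infty)$. If $T<\infty$ and $z$ is bounded, then $\|u(t)\|_{H^3}$ is unbounded.
\end{Prop}

\begin{proof}
For $j\geq2$, the function $v=\Delta^ju$ satisfies
$$v_t=ia\Delta v+i(2j\nabla a+2a\beta\nabla u)\cdot\nabla v+G_j,\qquad \|G_j\|_{L^2}\leq C(1+\|\nabla^2u\|_{L^\infty})\|u\|_{H^{2j}},$$
by the Moser inequalities, with $C$ depending on $\|z\|_{L^\infty}$. Differentiate $\int\varpi|v|^2$, where $\varpi=a^{2j-1}e^{2f}$. The terms containing $\im(\bar v\nabla v)$ cancel, because $\nabla(\varpi a)=\varpi\re(2j\nabla a+2a\beta\nabla u)$. The terms containing $\nabla|v|^2$ are integrated by parts. Hence
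\begin{equation}\label{tame}
\frac d{dt}\int\big(\varpi|v|^2+|u|^2\big)\leq C(1+\|\nabla^2u\|_{L^\infty})\|u\|^2_{H^{2j}} .
\end{equation}
Adding $-\nu\Delta^2u$ to the right side of \eqref{ueq} gives a semilinear parabolic equation. It satisfies \eqref{tame} uniformly in $0<\nu\leq1$, with $C$ now depending also on $\|u\|_{H^6}$. Letting $\nu\to0$ gives an $H^\infty$ solution, on a time interval controlled by $\|z_0\|_{H^6}$.

For the difference $v$ of two solutions, the same computation with $j=0$ and the inequality $\|\nabla v\|_{L^4}^2\leq C\|v\|_{L^2}\|\nabla^2v\|_{L^\infty}$ give uniqueness. Uniqueness preserves the symmetry. Finally, if $\|u\|_{H^3}$ is bounded, then $\|\nabla^2u\|_{L^\infty}\leq C\log(e+\|u\|_{H^4})$ by the Brezis--Gallou\"et inequality \cite{BG}. Then \eqref{tame} bounds every Sobolev norm up to time $T$, and the solution continues.
\end{proof}

From here until the end of Lemma \ref{H3} we assume that the maximal time is finite and that $z$ is bounded. We translate time so that the maximal time is $0$. Implicit constants depend on $m$, on the equation, on the mass and energy, and on $\sup|z|$.

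The first two terms of the energy density add up to $a^2|\nabla|z||^2+\rho|\nabla\theta|^2$. So $z$ and $u$ are bounded in $H^1$. Write $u=e^{im\vartheta}u(t,r)$ and define
$$\psi=u_r-\frac mr u,\qquad \om=|\psi|+\frac{|u|}r,\qquad y=\int_0^r\frac{dr'}{b},\qquad g=\im(\pa\sigma\,u_y).$$
Then $y\approx r$, $\pa_y=b\,\pa_r$ and $|g|\ls|u||\psi|$. The energy bound and the identity $(r^{-m}u)_r=r^{-m}\psi$ give
\begin{equation}\label{basic}
\int_0^\infty\om^2\,r\,dr\ls1,\qquad \frac{|u(r)|}r\leq\int_r^\infty|\psi|\,\frac{dr'}{r'} .
\end{equation}
Let $A=\pa_ty|_r-g$ and
$$D=\pa_t|_y+A\,\pa_y=\pa_t|_r-g\,\pa_y .$$
Note that $A=0$ at the origin and $Dr=-bg$.

The symbol $Q_j$ denotes any homogeneous polynomial of degree $j$ in $\psi,\bar\psi,u/r,\bar u/r$ whose coefficients are smooth functions of $u$. Thus $|Q_j|\ls\om^j$, $u_y=Q_1$ and $(u/r)_y=Q_1/r$. The letters $c,c',c''$ denote smooth functions of $u$, and $c_0=(m+\frac12)(m+\frac32)$.

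\begin{Prop}\label{red}
There is a function $E$ with $|E|\approx1$ such that $\chi=r^{1/2}E\psi$ satisfies
\begin{equation}\label{chi}
D\chi+\tfrac12A_y\chi=i\chi_{yy}-iV\chi+P,
\end{equation}
where $V$ is real and the following statements hold.
\begin{enumerate}
\item[(i)] $A_y=\re(c\,\psi^2+c'\,\bar u\psi/r)$.
\item[(ii)] $V=c_0r^{-2}+Q_2+B$, with $B$ real and $B_y=Q_3+Q_2/r$.
\item[(iii)] $E_y=Q_1E$ and $DE/E=-iV+O(|\psi_r|+\om^2+r^{-2}+1)$.
\item[(iv)] $P=r^{1/2}E\,(d_1\psi+d_2\bar\psi+d_3|u|^2u/r-iW_ru)$, where
$$|d_j|\ls1,\qquad |\pa_rd_j|\ls1+\om,\qquad|\pa_r^2d_j|\ls1+|\psi_r|+\om^2+\om/r .$$
\end{enumerate}
In particular, $\chi$ and $P$ are bounded in $L^2(dy)$.
\end{Prop}

\begin{proof}
In this proof time derivatives are taken at fixed $r$. Equation \eqref{ueq} becomes
\begin{equation}\label{rad}
u_t=ia\big(u_{rr}+u_r/r+\beta u_r^2\big)+i\big(\ell-m^2/r^2\big)u .
\end{equation}
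Set $\nabla_r=\pa_r+\beta u_r$ and $\nabla_t=\pa_t+\beta u_t$. Using $1+\beta u=1/a$, we find
$$u_t=ia\Big(\nabla_r+\frac{1+m/a}r\Big)\psi+i\ell u,\qquad \nabla_t\psi=\Big(\nabla_r-\frac m{ar}\Big)u_t .$$
Let $F=\exp\int_0^r\beta u_r$. Then $|F|=e^f$ and $F_t/F=\beta u_t-iB_0$, where $B_0=2\int_0^r\bar\pa\beta\,\im(\bar u_ru_t)$ is real. With $\nu=\frac12+\frac ma$, the function $\phi=r^{1/2}F\psi$ satisfies
\begin{align*}
\phi_t&=i\Big(\pa_r-\frac\nu r\Big)a\Big(\pa_r+\frac\nu r\Big)\phi-iB_0\phi+ir^{1/2}F\big(\ell_ru+\ell\psi/a\big).
\end{align*}
The second order operator equals $\pa_ra\pa_r-U$, where
$$U=\frac{a\nu(1+\nu)}{r^2}-\frac{a_r}{2r}=\frac{c_0}{r^2}+Q_2 .$$
Put $\Theta=\frac12\int_0^yg\,dy$ and $E=b^{1/2}e^{i\Theta}F$, so that $\chi=b^{1/2}e^{i\Theta}\phi$. We have
$$b^{1/2}\pa_ra\pa_rb^{-1/2}=\pa_y^2-\tfrac14\sigma_{yy}-\tfrac1{16}\sigma_y^2,\qquad A_y=-\tfrac12\sigma_t-g_y .$$
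Therefore
\begin{gather*}
D\chi+\tfrac12A_y\chi=i\chi_{yy}-i\mathcal V\chi+ir^{1/2}E(\ell_ru+\ell\psi/a),\\
\mathcal V=U+B_0+\tfrac14\sigma_{yy}+\tfrac1{16}\sigma_y^2+\tfrac14g^2-\Theta_t .
\end{gather*}
Now $\Theta_t=\frac12\im(\pa\sigma\,u_t)-\int_0^r\pa\bar\pa\sigma\,\im(\bar u_ru_t)$. By \eqref{rad}, the terms containing $u_{rr}$ in $\frac14\sigma_{yy}$ and in $\frac12\im(\pa\sigma\,u_t)$ are equal, so they cancel. Since $\pa\sigma$ is $\bar u$ times a real function, we get
$$\mathcal V=\frac{c_0}{r^2}+Q_2-\frac12\ell\,u\,\pa\sigma+\int_0^r\kappa_0\im(\bar u_ru_t),\qquad \kappa_0=2\bar\pa\beta+\pa\bar\pa\sigma .$$
Moreover
$$\im(\bar u_ru_t)=\frac a2\pa_r|u_r|^2+a|u_r|^2\Big(\frac1r+f_r\Big)+\Big(\ell-\frac{m^2}{r^2}\Big)\re(\bar u_ru).$$
The terms of $\mathcal V$ containing $\ell$ add up to
$$V_\ell=-\frac12\ell\,u\,\pa\sigma+\int_0^r\kappa_0\,\ell\re(\bar u_ru),$$
which is bounded by \eqref{basic}. Set $V=\mathcal V-V_\ell$ and $P=ir^{1/2}E(\ell_ru+\ell\psi/a-V_\ell\psi)$. This gives (iv), and integrating $\frac12\kappa_0a\,\pa_r|u_r|^2$ by parts gives (ii).

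The same formulas show that $E_t/E=O(|u_t|)-i\int_0^r\kappa_0\im(\bar u_ru_t)$, and (iii) follows. Finally, \eqref{rad} gives
$$A_y=\im\big((a\beta\,\pa\sigma-2b\,\pa^2b)u_r^2+a\,\pa\sigma\,u_r/r\big).$$
The coefficient of $u_r^2$ is $\bar u^2$ times a real function, and $\bar uu_r=\bar u\psi+m|u|^2/r$. This proves (i).
\end{proof}

For $t<0$, the function $\chi$ is $y^{m+3/2}$ times a smooth even function of $y$. Hence no boundary terms arise at the origin below. Unless stated otherwise, spatial integrals and the norms $\|\cdot\|_q$ now refer to $dy$.

\begin{Lem}\label{ident}
Suppose that $Dv+\frac12A_yv=iv_{yy}+F$, and put $n_v=|v|^2$, $p_v=\im(\bar vv_y)$. Then $4n_v|v_y|^2-4p_v^2=(\pa_yn_v)^2$, and for real weights $\vp$,
\begin{align}
\frac d{dt}\int\vp n_v&=\int\big(n_vD\vp+2\vp_yp_v+2\vp\re(\bar vF)\big),\label{mass}\\
\frac d{dt}\int\vp p_v&=\int\big(p_vD\vp+2\vp_y|v_y|^2+\tfrac12\vp_{yy}\pa_yn_v-\vp A_yp_v+\vp\im(\bar Fv_y+\bar vF_y)\big).\label{mom}
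\end{align}
\end{Lem}

\begin{proof}
The first identity is algebraic. For the others, integrate against $\vp$ the identities
\begin{gather*}
(D+A_y)n_v+2\pa_yp_v=2\re(\bar vF),\\
(D+2A_y)p_v+\pa_y\big(2|v_y|^2-\tfrac12\pa_y^2n_v\big)=\im(\bar Fv_y+\bar vF_y).\qedhere
\end{gather*}
\end{proof}

We write $n=|\chi|^2$ and $p=\im(\bar\chi\chi_y)$. Observe that $n\,dy\approx|\psi|^2r\,dr$, so $n$ plays the role of the energy density.

\section{Auxiliary Problem}

In this section we study \eqref{chi} outside a parabola with vertex at the possible singularity. The goal is the following result.

\begin{Th}\label{noconc}
For every $\del>0$ there are $R_0>0$ and $t_*<0$ such that
\begin{equation}\label{small}
\int_{r<R_0}n\leq\del^2,\qquad \sup_{r<R_0}|u|\leq\del\qquad\text{for all } t_*\leq t<0 .
\end{equation}
\end{Th}

We first show that the energy inside the parabola is small on average.

\begin{Lem}\label{virial}
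For every $C_1>0$, we have $\displaystyle\lim_{R\to0}R^{-2}\int_{-R^2}^0\int_{|x|<C_1R}|\nabla z|^2\,dx\,dt=0$.
\end{Lem}

\begin{proof}
Let $z_*$ be a weak $H^1$ limit of $z(t_j)$, where $t_j\to0$. Since $m\neq0$, we have $z_*/r\in L^2(\BR^2)$. Hence $\|z_*\|_{L^2(|x|<\varrho)}=o(\varrho)$ as $\varrho\to0$. For a cutoff $\vp$, the equation $\rho_t=-2\dv\im(\bar z\nabla z)$ gives $|\frac d{dt}\|\vp z\|_{L^2}|\ls\|\nabla\vp\|_{L^\infty}$. It follows that
$$\|z(t)\|_{L^2(|x|<\varrho)}\leq o(\varrho)+C|t|/\varrho .$$
Taking $\varrho$ to be an arbitrarily large multiple of $R$, we obtain, for each fixed $K$,
\begin{equation}\label{lmass}
\sup_{-R^2\leq t<0}\|z(t)\|_{L^2(|x|<KR)}=o(R).
\end{equation}
For a compactly supported vector field $X$, the derivative of $\int X\cdot\im(\bar z\nabla z)\,dx$ is the first variation of $\mathcal E$ in the direction $X\cdot\nabla z+\frac12(\dv X)z$. For $X=\vp(r)x$ this equals
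\begin{multline*}
2\int\vp\big((\rho a^2)'|\nabla|z||^2+\rho|\nabla\theta|^2\big)dx-\int\big(\rho X\cdot\nabla W+(\rho l-L)\dv X\big)dx\\
+O\Big(\int\big(|r\vp'|+|r^2\vp''|\big)\big(|\nabla z|^2+|z|^2/r^2\big)dx\Big).
\end{multline*}
By $(A_2)$ the first term controls $\int\vp|\nabla z|^2dx$. Choose $\vp$ to decrease from $1$ to $0$ between $r=C_1R$ and $r=KC_1R$, with $|r\vp'|+|r^2\vp''|\ls1/\log K$. Integrate over $[-R^2,0)$. The boundary terms are $o(R^2)$ by \eqref{lmass}, and the second term contributes $O_K(R^4)$. So the upper limit in the statement is $O(1/\log K)$, and $K$ is arbitrary.
\end{proof}

An average bound does not exclude energy that arrives from far away at the last moment. To exclude this, we normalize \eqref{chi} at infinity. By Proposition \ref{red},
$$|A_y|+|V-B|\ls\frac nr+\frac1{r^2},\qquad |B_y|\ls\frac{n^{3/2}}{r^{3/2}}+\frac1{r^3}.$$
So $A$ and $B$ have limits $A_\infty(t)$ and $B_\infty(t)$ as $y\to\infty$, and $|A-A_\infty|\ls1/r$.

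Let $\xi'(t)=A_\infty(t)$. Then $\pa_ty|_r=\xi'+O(r^{-1}+|\psi|)$. Integrating in time and averaging over $R<r<2R$ gives $|\xi(t)-\xi(t')|\ls R+|t-t'|/R$ for all $R>0$. We can therefore normalize $\xi$ so that $|\xi(t)|\ls|t|^{1/2}$.

In the rest of this section we use the coordinate $s=y-\xi(t)$, and we multiply $\chi$ by $\exp(i\int B_\infty dt)$. These changes replace $A$ and $V$ in \eqref{chi} by $A-A_\infty$ and $V-B_\infty$, which we again call $A$ and $V$. There is a constant $Y\geq1$ such that $s\approx r$ for $s\geq Y|t|^{1/2}$. For $s_0\geq Y|t|^{1/2}$ we then have
\begin{equation}\label{ext}
|A(t,s_0)|\ls\frac1{s_0},\qquad \int_{s_0}^\infty s\,(A_s^2+V^2)\,ds\ls\frac1{s_0^2}+\int_{s_0}^\infty\frac{n^2}s\,ds .
\end{equation}
For the nonlocal part of $V$ we used
$$\Big(\int_s^\infty\frac{n^{3/2}}{s'^{3/2}}\Big)^2\leq\int_{s_0}^\infty\frac{n^2}{s'}\ \int_s^\infty\frac n{s'^2},\qquad \int_{s_0}^\infty s\int_s^\infty\frac n{s'^2}\,ds'\,ds\ls1 .$$

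For small $R$, \emph{rescaling by $R$} means replacing $\chi$ by $R^{1/2}\chi(R^2t,Rs)$, and $A,V,P$ by $RA$, $R^2V$, $R^{5/2}P$ at the same point. This preserves \eqref{chi}, \eqref{ext} and $\|\chi\|_2\ls1$, and it gives $\|P\|_2\ls R^2$. The auxiliary problem is the rescaled equation on $-1\leq t<0$, $s\geq Y$.

Let $\Pi_\la$, $\la\in\pm2^{\mathbb Z}$, be smooth one-sided Littlewood--Paley projections in $s$, with symbols supported between $\la/2$ and $2\la$. Negative $\la$ corresponds to incoming waves. Fix a smooth function $\theta_0$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix also a real $\gamma_0\in C_c^\infty(0,1)$ with $\int\gamma_0^2=1$.

\begin{Lem}\label{exterior}
Rescale by $R$, and let $w=\theta_0(s-Y-1)\chi$ and $v=\Pi_\la w$, where $|\la|\geq1$. Define $F_\la$ by
$$Dv+\tfrac12A_sv=iv_{ss}+F_\la+\Pi_\la\big(\theta_0(s-Y-1)P\big)\qquad(s>Y+1).$$
Then, uniformly in $R$ and in $s_1\geq Y+4$,
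$$\int_{-1}^0\int_{s_1}^{s_1+1}|v|^2\ls|\la|^{-1},\qquad \int_{-1}^0\int_{Y+4}^\infty|v||F_\la|\ls|\la|^{-1/12}.$$
\end{Lem}

\begin{proof}
We work on $[-1,t_1]$ with $t_1<0$. There the quantity
$$\Phi(s_0)=\iint_{s>s_0}\frac{n^2}s\,ds\,dt$$
is finite for $s_0\geq Y$. No constant will depend on $t_1$.

Fix $s_0\geq Y$ and a dyadic $\varepsilon\leq1$. More generally than in the statement, let $\theta=\theta_0((s-s_0)/\varepsilon)$, $w=\theta\chi$ and $v=\Pi_\la w$, with $|\la|\geq1/\varepsilon$. Redefine $A$ to be $A(t,s_0)$ for $s<s_0$, and put
$$S=\varepsilon^{-8}+\Phi(s_0).$$
Then $Dv+\frac12A_sv=iv_{ss}+F$ with $F=F^1+F^2+\Pi_\la(\theta P)$, where
$$F^1=[A\pa_s+\tfrac12A_s,\Pi_\la]w-i\Pi_\la(Vw),\qquad F^2=\Pi_\la\big(A\theta'\chi-2i(\theta'\chi)_s+i\theta''\chi\big).$$

\emph{Step 1: the source.} If $K_\la$ is the kernel of $\Pi_\la$, then
$$[A\pa_s,\Pi_\la]w(s)=\int K_\la'(h)\big(A(s)-A(s-h)\big)w(s-h)\,dh+\Pi_\la(A_sw).$$
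Write the difference of $A$ as an integral of $A_s$, and note that $\int\langle h\rangle(|K_\la|+|hK_\la'|)\,dh\ls1$. H\"older's inequality and \eqref{ext} then give the space-time bounds
\begin{equation}\label{source}
\big\|\langle s\rangle^{1/4}(|F^1|+|A_sv|)\big\|_{L^{4/3}}\ls S^{3/4},\qquad \big\|\langle s\rangle^{-1/4}(|v|+|v_s/\la|)\big\|_{L^4}\ls S^{1/4}.
\end{equation}
The decay of $K_\la$ gives $\|F^2(t)\|_{L^2(s>s_0+2\varepsilon)}\ls\varepsilon^{-3}|\la|^{-1}$. Therefore
\begin{equation}\label{source2}
\iint_{s>s_0+2\varepsilon}\big(|F|+|A_sv|\big)\big(|v|+|v_s/\la|\big)\ls S .
\end{equation}

\emph{Step 2: local smoothing.} For $s_1\geq s_0+2\varepsilon$, let $\gamma=\varepsilon^{-1/2}\gamma_0((s-s_1)/\varepsilon)$ and $\zeta=\int_{-\infty}^s\gamma^2$. Split $\gamma$ at frequency $|\la|/8$. This writes $\gamma v$ as a function with frequencies between $\la/4$ and $4\la$, plus a remainder of size $O(\varepsilon^{-4}\la^{-2})$ in $H^1$. Since $\int\gamma^2p_v=\im\int\overline{\gamma v}\,(\gamma v)_s$, we get
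\begin{equation}\label{gard}
\operatorname{sgn}(\la)\int\gamma^2p_v\geq\frac{|\la|}8\|\gamma v\|_2^2-\frac{C}{\varepsilon^{8}|\la|},\qquad \|\gamma v_s\|_2\ls|\la|\|\gamma v\|_2+\varepsilon^{-4}.
\end{equation}
Now \eqref{mass} with $\vp=\zeta$ and \eqref{source2} yield
\begin{equation}\label{smooth}
\iint\gamma^2\big(|\la||v|^2+|v||v_s|\big)\ls S .
\end{equation}

\emph{Step 3: interaction Morawetz estimate.} Take $s_1=s_0+2\varepsilon$ and $\vp=\int_{-\infty}^s\zeta n_v$ in \eqref{mom}. Then $0\leq\vp\ls1$ and
$$D\vp=-2\zeta p_v+\int_{-\infty}^s\big(\gamma^2(An_v+2p_v)+2\zeta\re(\bar vF)\big).$$
The main terms of \eqref{mom} are
$$-2\zeta p_v^2+2\zeta n_v|v_s|^2+\tfrac12\pa_s(\zeta n_v)\pa_sn_v=\zeta(\pa_sn_v)^2+\tfrac12\gamma^2n_v\pa_sn_v .$$
Integrate the term containing $F_s$ by parts. Since $\|p_v\|_1+\|n_v\|_\infty\ls|\la|$, the estimates \eqref{source2} and \eqref{smooth} bound every term other than $\zeta(\pa_sn_v)^2$ by $C|\la|S$. Averaging \eqref{smooth} over $s_1$ as well, we obtain
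$$\iint_{s>s_0+3\varepsilon}(\pa_sn_v)^2\ls|\la|S,\qquad \iint_{s>s_0+3\varepsilon}s^{-3/2}n_v\ls\frac S{|\la|}.$$
On this half-line, $\|n_v\|_1\ls1$ implies $\|n_v\|_\infty\ls\|\pa_sn_v\|_2^{2/3}$ and $\int n_v/s\ls(\int s^{-3/2}n_v)^{2/3}$. H\"older's inequality in time gives
\begin{equation}\label{gain}
\iint_{s>s_0+3\varepsilon}\frac{|v|^4}s\ls|\la|^{-1/3}S .
\end{equation}

\emph{Step 4: iteration.} The frequencies of $w$ below $1/\varepsilon$ contribute $O(1/\varepsilon)$ to $\Phi$, by Bernstein's inequality. Summing the fourth roots of \eqref{gain} over $\la$, we find
$$\Phi(s_0+3\varepsilon)\leq C\varepsilon^{-8}+C\varepsilon^{1/3}\Phi(s_0).$$
Choose a dyadic $\varepsilon_0\leq1/6$ with $C\varepsilon_0^{1/3}\leq2^{-9}$, and let $\varepsilon_j=2^{-j}\varepsilon_0$. Then
$$\Phi(Y+6\varepsilon_j)\leq C\varepsilon_0^{-8}2^{8j}+2^{-9}\Phi(Y+6\varepsilon_{j+1}).$$
Since $\Phi(Y)<\infty$, iteration gives $\Phi(Y+1)\ls1$.

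Now take $s_0=Y+1$ and $\varepsilon=1$, so that $S\ls1$ and $F_\la=F^1+F^2$. The first assertion follows from \eqref{smooth}. The second follows from \eqref{source}, \eqref{gain} and the bound for $F^2$.
\end{proof}

The gain $|\la|^{-1/12}$ allows us to trace incoming waves back through infinitely many scales.

\begin{Lem}\label{inflow}
There is a constant $C_1$ with the following property. For every $\kappa>0$ there is $\tau\in(0,1)$ such that, for all sufficiently small dyadic $R$,
$$\int_{r<R}n(t')\leq\int_{r<C_1R}n(t)+\kappa\qquad\text{whenever }-\tau R^2\leq t<t'<0 .$$
\end{Lem}

\begin{proof}
Fix a large $Y_1\geq2(Y+4)$. Put $\gamma_1=\gamma_0(\cdot-Y_1)$ and $\zeta_1=\int_{-\infty}^s\gamma_1^2$. Let $R<R_*$ be small dyadic numbers, and let $K\geq1$ be dyadic. In the unscaled variables define
$$\zeta(t,s)=\zeta_1\Big(\frac s{\max(|t|^{1/2},R)}\Big),\qquad w^\varrho=\theta_0(s/\varrho-Y-1)\chi .$$
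Divide $[-R_*^2,0)$ into the intervals $I_\varrho=[-\varrho^2,-\varrho^2/4]$, for dyadic $\varrho\in(R,R_*]$, and $I_R=[-R^2,0)$.

Let $\la\geq K/R$. On $I_\varrho$ apply \eqref{mass} to $v=\Pi_{-\la}w^\varrho$ with the weight $\zeta$. After rescaling by $\varrho$, the weight is supported in $s\geq Y+4$. Its derivatives are bounded and are supported in a fixed interval. So Lemma \ref{exterior} bounds the terms containing $D\zeta$ and $F_{-\la}$ by $C(\la\varrho)^{-1/12}$.

Because the frequency is negative, \eqref{gard} gives
$$2\int_{I_\varrho}\int\zeta_sp_v\leq-\frac\la4\int_{I_\varrho}\int\zeta_s|v|^2+\frac C{\la\varrho}.$$
At $t=-\varrho^2/4$ we pass from $w^\varrho$ to $w^{\varrho/2}$. Their difference is supported at distance at least $\varrho$ from the support of $\zeta$. So $\int\zeta|v|^2$ changes by $O(1/\la\varrho)$.

Now sum over $\varrho$ and over $\la\geq K/R$. By almost orthogonality, the terms containing $P$ contribute $O(R_*^2)$ in total. Thus
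\begin{equation}\label{inc}
\sum_{\la\geq K/R}\la\int_{I_R}\int\zeta_s|\Pi_{-\la}w^R|^2\ls\sum_{\la\geq K/R}\|\Pi_{-\la}w^{R_*}(-R_*^2)\|_2^2+K^{-1/12}+R_*^2 .
\end{equation}
For fixed $R_*$, the sum on the right tends to $0$ as $R\to0$.

Rescale by $R$, which leaves the left side of \eqref{inc} unchanged, and apply \eqref{mass} to $\chi$ itself. By the frequency localization in Step 2 above, the functions $\gamma_1\Pi_\la w$ are almost orthogonal. Those with $\la>0$ have positive frequencies, up to errors that are summable in $H^1$. Hence
$$\frac d{dt}\int\zeta_1n=2\im\int\overline{\gamma_1w}\,(\gamma_1w)_s+O(1)\geq-CK-C\sum_{\la\geq K}\la\|\gamma_1\Pi_{-\la}w\|_2^2 .$$
Also $\frac d{dt}\int n=O(R^2)$. So for $-\tau\leq t<t'<0$,
$$\int(1-\zeta_1)n(t')\leq\int(1-\zeta_1)n(t)+C\big(K\tau+K^{-1/12}+R_*^2\big)+o(1)\qquad(R\to0).$$
In the unscaled variables, $1-\zeta_1(s/R)$ equals $1$ for $r<R$ if $Y_1$ is large, and it vanishes for $r>C_1R$. It remains to choose $R_*$, $K$ and $\tau$, in this order.
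\end{proof}

\begin{proof}[Proof of Theorem \ref{noconc}]
Given $\kappa>0$, take $\tau$ from Lemma \ref{inflow}. By Lemma \ref{virial}, for small dyadic $R$ there is $t_*\in[-\tau R^2,0)$ with $\int_{r<C_1R}n(t_*)\leq\kappa$. Hence $\int_{r<R}n\leq2\kappa$ on $[t_*,0)$. By \eqref{basic}, $|u|\ls\kappa^{1/2}+r/R$ for $r<R$ at these times. Choose first $\kappa$, and then $R_0/R$, small.
\end{proof}

\section{Proof of Theorem \ref{main}}

We return to the coordinate $y$ and to the functions of Proposition \ref{red}. Set
$$\|\chi\|_{(j)}=\sum_{i=0}^j\|y^{i-j}\pa_y^i\chi\|_2,\qquad j=1,2 .$$
We shall bound these two norms in turn, and then contradict Proposition \ref{local}.

Let $q$ denote any function of the form $c(u)E^{-2}$, and $\tilde q$ any function of the form $(c'u+c''\bar u)/(rE)$. Thus $|q|\ls1$, $|q_y|\ls\om$, $|\tilde q|\ls|u|/r$ and $|\tilde q_y|\ls\om^2+\om/r$. Proposition \ref{red} gives
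\begin{equation}\label{struct}
\begin{aligned}
A_y&=r^{-1}\re(q\chi^2)+r^{-1/2}\re(\tilde q\chi),\\
V_y&=-2c_0r^{-3}+r^{-1}\re(q\chi\chi_y)+r^{-1/2}\re(\tilde q\chi_y)+O\big(|n_y|/r+\om^3+\om^2/r\big).
\end{aligned}
\end{equation}
Let $\del$ be small, and take $R_0,t_*$ from Theorem \ref{noconc}. Let $J=[t_0,t_1]\subset[t_*,0)$ and
$$\mu=1+\sup_J\|\chi\|_{(1)} .$$
Implicit constants in the next two lemmas are independent of $\del$, $R_0$ and $J$. On $J$ we have $n\ls\min(\mu,\mu^2r)$. With \eqref{basic} and \eqref{small} this gives
\begin{equation}\label{point}
|\psi|\ls\mu,\qquad \om\ls\mu^{3/4}r^{-1/4},\qquad n\ls\del\mu\ \text{ for } r<R_0 .
\end{equation}
Splitting the integral at $r=1/\mu$, we get $\|r^{1/2}\om^2\|_2\ls\mu$. Hence $\|r^{1/2}\psi_r\|_2\ls\mu$ and, by Proposition \ref{red}(iv), $\|P\|_{(1)}\ls\mu$.

\begin{Lem}\label{mor}
If $\del$ is small enough, and $|J|$ is small enough in terms of $\del$ and $R_0$, then
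$$\int_J\int\Big(\frac n{r^3}+n_y^2+n^4\Big)+\sup_{R>0}\frac1R\int_J\int_{r<R}|\chi_y|^2\ls\mu .$$
\end{Lem}

\begin{proof}
For $j=1,2$ we have
$$2i\chi^jp=\tfrac2j\pa_y(n\chi^j)-(1+\tfrac2j)\chi^jn_y,\qquad n\,\pa_y(\chi^j)=\pa_y(n\chi^j)-\chi^jn_y .$$
So \eqref{struct} implies $A_yp+V_yn=-2c_0n/r^3+\pa_yZ_0+Z_1$, where
$$|Z_0|\ls\om^2n,\qquad |Z_1|\ls\om|\psi||n_y|+(\om^3+\om^2/r)\,n .$$
Put $\eta=r\om\ls|u|+(rn)^{1/2}$ and
$$X=\int_J\int\Big(\frac n{r^3}+n_y^2\Big),\qquad X_1=\int_J\int(\eta^2+\eta^4)\frac n{r^3}.$$
If $0\leq\vp\ls1$ and $0\leq\vp_y\ls n+1/r$, then \eqref{mom} gives
\begin{equation}\label{mor1}
\int_J\int\Big(pD\vp+2\vp_y|\chi_y|^2+\tfrac12\vp_{yy}n_y+2c_0\vp\frac n{r^3}\Big)\ls\mu+(XX_1)^{1/2}+X_1 .
\end{equation}
First take $\vp=1+\int_0^yn$. Then $D\vp=-2p+O(1)$, and the first three terms add up to $n_y^2+O(|p|)$. Hence $X\ls\mu+X_1$.

The integrand of $X_1$ is at most a constant times
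$$|u|^2\frac n{r^3}+\Big(\frac n{r^3}\Big)^{2/3}(n^4)^{1/3}+\Big(\frac n{r^3}\Big)^{1/3}(n^4)^{2/3}.$$
Since $\|n\|_\infty^3\ls\|n_y\|_2^2$, we have $\int n^4\ls\|n_y\|_2^2$ and $\int_{r<R_0}n^4\ls\del^2\|n_y\|_2^2$. Also $\int_{r>R_0}n/r^3\ls R_0^{-3}$. The inequalities of H\"older and Young now give
$$X_1\leq C\del^{2/3}X+C(\del,R_0)|J| .$$
Thus $X+X_1\ls\mu$.

Next take $\vp=r/(r+R)$ in \eqref{mor1}. Here $|D\vp|+|\vp_{yy}|\ls(\om+1/r)\vp_y$ and $\vp_y\ls1/r$. Therefore
$$|pD\vp|+|\vp_{yy}n_y|\leq\vp_y|\chi_y|^2+C(1+\eta^2)\,n/r^3 .$$
This gives $\int_J\int\vp_y|\chi_y|^2\ls\mu$, which completes the proof.
\end{proof}

\begin{Lem}\label{H2}
The norm $\|\chi(t)\|_{(1)}$ is bounded as $t\to0$.
\end{Lem}

\begin{proof}
Let $\mathcal H=\int(|\chi_y|^2+c_0n/r^2)\approx\|\chi\|_{(1)}^2$. From \eqref{chi},
$$\mathcal H'=\int\Big(-2A_y|\chi_y|^2-\tfrac12A_{yy}n_y-2V_yp-4c_0\frac{bp}{r^3}+2c_0\frac{bgn}{r^3}\Big)+O(\mu^2).$$
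Insert \eqref{struct}. The leading terms in $p/r^3$ cancel. For the quartic terms we use
$$\chi^2|\chi_y|^2=\chi\chi_yn_y-n\chi_y^2,\qquad 2i\chi\chi_yp=2n\chi_y^2-\chi\chi_yn_y .$$
For a suitable $q$, this yields
$$\mathcal H'=\re\int\frac qr\,n\chi_y^2+O\Big(\mu^2+\int\mathcal R\Big),$$
where
$$\mathcal R=\frac{|\chi||\chi_y||n_y|}r+\frac{|u|}r|\psi||\chi_y|^2+\Big(\om^3+\frac{\om^2}r\Big)|\chi||\chi_y|+\Big(\om^4+\frac{\om^2}{r^2}\Big)n .$$

The remaining quartic term is removed by the correction $\mathcal K=\int r^{-1}q\chi^3\bar\chi$. By Proposition \ref{red}(iii),
$$Dq=2iVq+O\big(r^{-1/2}|\chi_y|+\om^2+r^{-2}+1\big),$$
so $V$ drops out of $\mathcal K'$. Moreover
$$3\chi^2\bar\chi\chi_{yy}-\chi^3\bar\chi_{yy}=\pa_y(3\chi^2\bar\chi\chi_y-\chi^3\bar\chi_y)-6n\chi_y^2 .$$
Hence $\mathcal K'=-6i\int r^{-1}qn\chi_y^2+O(\mu^2+\int\mathcal R)$, and
\begin{equation}\label{mod}
\Big|\frac d{dt}\big(\mathcal H+\tfrac16\im\mathcal K\big)\Big|\ls\mu^2+\int\mathcal R .
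\end{equation}
Let $K$ be large, with $\del K\leq1$, and suppose that $\varrho:=K/\mu\leq R_0$. By \eqref{small} and \eqref{point},
$$|\mathcal K|\ls\del^2\mu^2+\mu/R_0\ls\mu^2/K .$$

Consider first the region $r>\varrho$. By Lemma \ref{mor} and a dyadic sum, $\int_J\int_{r>\varrho}r^{-j}|\chi_y|^2\ls\mu\varrho^{1-j}$ for $j>1$. Up to constants, the four terms of $\mathcal R$ are bounded by
$$\mu^{1/2}\frac{|\chi_y|}r|n_y|,\qquad \mu^{1/2}\frac{|\chi_y|^2}{r^{3/2}},\qquad \Big(n^2+\frac{|\chi|}{r^{3/2}}\Big)\frac{|\chi_y|}{r^{3/2}},\qquad \frac1r\Big(n^4+\frac n{r^3}\Big).$$
So Lemma \ref{mor} and the Cauchy--Schwarz inequality give $\int_J\int_{r>\varrho}\mathcal R\ls K^{-1/2}\mu^2$.

In the region $r<\varrho$, \eqref{small} and \eqref{point} give $r^2\om^2\ls\del K\leq1$. Therefore $\mathcal R\ls\om^2(|\chi_y|^2+n/r^2)$ and
$$\om^2\ls\big(\mu^{3/2}r^{-1/2}\big)^{5/6}\big(\del Kr^{-2}\big)^{1/6}=(\del K)^{1/6}\mu^{5/4}r^{-3/4}.$$
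By Lemma \ref{mor}, $\int_J\int_{r<\varrho}r^{-3/4}(|\chi_y|^2+n/r^2)\ls\mu\varrho^{1/4}$. So this region contributes $O(\del^{1/6}K\mu^2)$.

Integrating \eqref{mod}, we conclude that either $\mu\leq K/R_0$ or
$$\mu^2\ls1+\mathcal H(t_0)+\big(K^{-1/2}+\del^{1/6}K+|J|\big)\mu^2 .$$
Choose $K$ large, then $\del$ small, and then $t_0$ close to $0$. The last term is absorbed, and $\mu$ is bounded independently of $t_1$.
\end{proof}

\begin{Lem}\label{H3}
The norm $\|u(t)\|_{H^3(\BR^2)}$ is bounded as $t\to0$.
\end{Lem}

\begin{proof}
Constants may now depend on the bound of Lemma \ref{H2}. Put $\mu_2=e+\|\chi\|_{(2)}$ and $G=1+\|\om\|_\infty$. We have $|\chi_y|+|\chi|/y\ls y^{1/2}\mu_2$. So $|\psi|\ls\min(1,r\mu_2)$, and also $\int|\psi|^2dr/r\ls1$. Splitting the integral in \eqref{basic} at $1/\mu_2$ and at $1$, we get $G^2\ls\log\mu_2$.

Differentiate $\psi=r^{-1/2}E^{-1}\chi$ and the formula for $P$. Proposition \ref{red}(iii) and (iv) give $\|r^{1/2}\psi_r\|_2\ls1$ and
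\begin{equation}\label{psi2}
\|\psi_r\|_\infty+\big\|r^{1/2}\big(|\psi_{rr}|+|\psi_r|/r+|\psi|/r^2\big)\big\|_2+\|P\|_{(2)}\ls\mu_2+G^2 .
\end{equation}
Let $H=-\pa_y^2+c_0y^{-2}$. Then
$$\|H\chi\|_2^2=\|\chi_{yy}\|_2^2+2c_0\|\chi_y/y\|_2^2+(c_0^2-6c_0)\|\chi/y^2\|_2^2 .$$
Since $c_0>3/2$, Hardy's inequality $\|\chi_y/y\|_2\geq\frac32\|\chi/y^2\|_2$ shows that $\|H\chi\|_2\approx\|\chi\|_{(2)}$.

Put $\tilde V=V-c_0y^{-2}$. Applying $H$ to \eqref{chi}, we obtain
$$\frac d{dt}\|H\chi\|_2\ls\|A_y\chi_{yy}\|_2+\|A\chi/y^3\|_2+\|P\|_{(2)}+\sum_{Z\in\{A_y,\tilde V\}}\big(\|Z_y\chi_y\|_2+\|Z_{yy}\chi\|_2\big).$$
Here $|A_y|+|A|/y\ls G^2$. Also $r=\int_0^yb$, with $|b-1|\ls G^2y^2$ and $|b_y|\ls G^2y$. So Proposition \ref{red} gives, for both choices of $Z$,
$$|Z_y|\ls G|\psi_r|+\frac{G^2}y+G^3,\qquad |Z_{yy}|\ls G|\psi_{rr}|+|\psi_r|^2+\frac{G^2}{y^2}+G^4 .$$
With \eqref{psi2} we conclude that
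$$\frac d{dt}\|H\chi\|_2\ls G^2\mu_2+G^4\ls\mu_2\log\mu_2 .$$
By Gronwall's inequality $\mu_2$ is bounded. Then \eqref{psi2} shows that $(\pa_{x_1}+i\pa_{x_2})u=e^{i(m+1)\vartheta}\psi$ is bounded in $H^2(\BR^2)$. Hence $u$ is bounded in $H^3(\BR^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $T<\infty$ and $z$ is bounded, then Lemma \ref{H3} contradicts Proposition \ref{local}. This proves (i).

For (ii), let $\mathcal E_0=\int(a^2|\nabla|z||^2+\rho|\nabla\theta|^2)\,dx$. For a vortex of degree $m$,
$$\int_0^{\sup\rho}a(s)\,ds\leq\int_0^\infty2a|z|\,\big|\pa_r|z|\big|\,dr\leq\frac{\mathcal E_0}{2\pi|m|}.$$
By $(A_2)$, $a(s)\geq a(1)s^{-1/2}$ for $s\geq1$. So a bound for $\mathcal E_0$ gives a bound for $\|z\|_{L^\infty}$.

If $l$ is bounded above, then $L(\rho)\leq C\rho$, and the conservation laws bound $\mathcal E_0$. In the other case $L(\rho)\leq\varepsilon\rho^3+C_\varepsilon\rho$ for every $\varepsilon>0$, and the same conclusion follows from the Gagliardo--Nirenberg inequality
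$$\int\rho^3dx\leq C\int\rho\,dx\int|\nabla\rho|^2dx .$$
Thus $T=\infty$ by (i). Negative times are treated by considering $\bar z(-t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
We follow Cazenave and Lions \cite{CL}. The dilation $z(\cdot/\la)$ leaves both gradient terms of $\mathcal E$ unchanged, and multiplies the mass and $\int\rho^2dx$ by $\la^2$. In particular $I_M<0$ for large $M$.

Let $z_j\in H^1_m$ satisfy $\|z_j\|_{L^2}^2\to M$ and $\mathcal E(z_j)\to I_M$. By the preceding proof $z_j$ is bounded in $H^1$. The embedding $H^1_m\subset L^4$ is compact, so a subsequence converges weakly to some $z$ with $\mathcal E(z)\leq I_M<0$. If $z$ had mass less than $M$, a dilation would give mass $M$ and energy below $I_M$. So $z\in\mathcal G$. Both gradient terms are weakly lower semicontinuous and their sum converges. Hence $z_j\to z$ in $H^1$.

Solutions are global by Theorem \ref{main}, and $\mathcal E$ is continuous on $H^1_m\subset L^\infty$. If stability failed, conservation of mass and energy would produce a sequence as above that stays away from $\mathcal G$. This is impossible.
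\end{proof}

\begin{Rem}
The condition $m\neq0$ forces $z$ to vanish at the origin. This is used in \eqref{lmass}, in the smallness of $u$ in \eqref{small}, and in the bound for the amplitude. We have not treated radial solutions ($m=0$) or solutions without symmetry. In the proof of part (i), condition $(A_2)$ enters only through Lemma \ref{virial}. Some geometric condition is to be expected, since equivariant Schr\"odinger maps into the sphere can concentrate energy \cite{MRR}. We do not know whether $(A_2)$ itself is necessary.
\end{Rem}

\end{document}
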